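\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cR}{\mathcal R}
\newcommand{\ff}{\mathfrak f}
\newcommand{\fs}{\mathfrak s}
\newcommand{\kk}{\mathsf k}
\newcommand{\nn}{\mathsf n}
\newcommand{\sa}{\mathsf a}
\newcommand{\bn}{\mathbf n}
\newcommand{\bmu}{\boldsymbol\mu}
\renewcommand{\Re}{\operatorname{Re}}

\title[Isometric embeddings of three-manifolds]{Smooth local isometric embeddings of Riemannian three-manifolds in $\R^6$}
\author{Claude}
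\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every point of a smooth Riemannian three-manifold has a neighbourhood which embeds smoothly and isometrically in $\R^6$. No assumption is made on the curvature. This answers Schl\"afli's question in dimension three. It extends results of Bryant--Griffiths--Yang, Nakamura--Maeda, Goodman--Yang and Poole, which require the curvature or its first derivative to be nonzero at the point. Instead of inverting the linearized equation, we correct errors through the near-resonant interaction of two families of small high-frequency waves.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A classical theorem of Janet~\cite{Jan} and Cartan~\cite{Car} says that a real-analytic Riemannian $n$-manifold embeds locally and isometrically in $\R^{n(n+1)/2}$, as Schl\"afli~\cite{Sch} had predicted in 1873. Their method does not apply to smooth metrics, and for these the answer depends on the dimension. For $n=2$ a smooth counterexample was recently given in~\cite{OAI}. For $n=4$ the smooth statement was proved by Long~\cite{Lon}, and dimensions $n\ge5$ are studied in the preprint~\cite{YW}.

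In dimension three the known results impose conditions on the curvature at the given point. Bryant, Griffiths and Yang~\cite{BGY} obtained a smooth local embedding in $\R^6$ when the Einstein tensor has rank at least two. Nakamura and Maeda~\cite{NM} and Goodman and Yang~\cite{GY} only need nonzero curvature; see~\cite{CCSWY} for another proof. Poole~\cite{Poo} treated points where the curvature vanishes but its covariant derivative does not. In this paper we remove all such conditions.

\begin{theorem}\label{th:main}
Every point of a smooth Riemannian three-manifold has a neighbourhood which admits a smooth isometric embedding in $\R^6$.
\end{theorem}

The dimension six cannot be lowered. Indeed, the $(k+1)$-jets of maps $\R^3\to\R^5$ have $5\binom{k+4}3$ parameters, while the $k$-jets of metrics have $6\binom{k+3}3$, which is more for $k\ge15$.

\medskip
\noindent\emph{Methods of proof.}
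The works cited above on $n=3$ invert the linearized equation and apply a Nash--Moser scheme. We use the reduction of the linearized equation from~\cite{BGY}, but never invert that equation at a general map. Several of our other ingredients have precedents. Changing a metric by fast oscillations is due to Nash~\cite{Nas}, and compensating their errors in advance appears in the work of K\"all\'en~\cite{Kal}. Our oscillations are free waves, treated by weakly nonlinear geometric optics~\cite{HMR}. Their mean effect is analogous to the null dust produced by gravitational waves~\cite{Bur,HL}. Gaining surjectivity by linearizing at a nontrivial solution is the idea of Coron's return method~\cite{Cor}. The new points are a near-resonant interaction which produces arbitrary functions of three variables, and the solvability of the resulting relaxed linear system.

\subsection{Precise statement of the main result}

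Let $B_r\subset\R^3$ be the closed ball of radius $r$ about $0$, and let $g_0$ be the Euclidean metric.

\begin{theorem}\label{th:precise}
There is a ball $\Omega\subset B_1$ about $0$ with the following property. For every family of metrics bounded in $C^\infty(B_1)$, each member $g$ with $\sup|g-g_0|$ sufficiently small is induced on $\Omega$ by a smooth map to $\R^6$.
\end{theorem}

To deduce Theorem~\ref{th:main}, choose coordinates with $g(0)=g_0$ and apply Theorem~\ref{th:precise} to $g_{ij}(tx)$ for small $t>0$. After rescaling we get an isometric immersion, which is an embedding near $0$.

\subsection{Outline of the proof}

We perturb the flat torus $u_*(x)=(e^{ix_1},e^{ix_2},e^{ix_3})$. The characteristic curve of its linearized equation is a triangle. For nearby maps the equation behaves near a vertex like $\partial_1\partial_2+c(x)\partial_3^2$, where $c$ is small but may change sign in an arbitrary way.

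Adding a high-frequency solution of the linearized equation, with covector $\xi$, changes the metric on average by a multiple of $\xi\otimes\xi$. The coefficient obeys a transport equation, so it is only a free function of two variables. We therefore use two families of waves, called \emph{sweeps} and \emph{pumps}, on two sides of the triangle. Their sum is almost characteristic on a surface whose position depends on the frequency of the sweep. This frequency supplies the third variable. We switch the waves on and off so that exact resonance never occurs. Then no new phases appear at any order, and every error can be removed except a slowly varying mean.

Varying the amplitudes acts on this mean through an underdetermined first-order system, the \emph{relaxed system}. Unlike the linearized equation, it reduces to transport equations coupled by bounded terms. This lets us correct the mean. The waves used at one step have a mean effect larger than they can correct, so we compensate for it during the preceding step.

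\subsection{Organization of the paper}

Sections~\ref{sec:alg} and~\ref{sec:an} contain algebraic and analytic preliminaries. In Section~\ref{sec:it} we prove Theorem~\ref{th:precise}, assuming a linear statement, Proposition~\ref{pr:inverse}. Section~\ref{sec:int} computes the interaction of the waves. In Section~\ref{sec:rel} we solve the relaxed system and prove Proposition~\ref{pr:inverse}. We use the standard pseudodifferential calculus~\cite[Chapter~18]{Hor} without comment.

\section{Algebraic preliminaries}\label{sec:alg}

\subsection{The characteristic cubic}

Write $\xi\odot\xi'=\frac12(\xi\otimes\xi'+\xi'\otimes\xi)$ and
\[
Q(w,w')_{ij}=\tfrac12(\partial_iw\cdot\partial_jw'+\partial_jw\cdot\partial_iw').
\]
A map $u$ induces the metric $Q(u,u)$, and the linearization is $L=2Q(u,\cdot)$. In this section $(k,i,j)$ is a cyclic permutation of $(1,2,3)$.

Let $u$ be $C^2$-close to $u_*$ and put $v=w\cdot du$. Then $\frac12Lw$ is the symmetrized covariant derivative of $v$ minus $w\cdot\mathrm{II}$, where $\mathrm{II}$ is the second fundamental form. For $u_*$ the components of $\mathrm{II}$ span $dx_1^2,dx_2^2,dx_3^2$. By the inverse function theorem on the Grassmannian, in general they span the three forms
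\[
\omega_k^2+2c_k\,\omega_i\odot\omega_j,\qquad \omega_k\in dx_k+\operatorname{span}(dx_i,dx_j),
\]
where the $\omega_k$ and the small numbers $c_k$ depend smoothly on the $2$-jet of $u$. We take components in the coframe $\omega_k$ and denote the dual frame by $e_k$.

Put $(\pi f)_k=f_{ij}-c_kf_{kk}$. The equation $Lw=f$ is equivalent to the first-order system $\pi Lw=\pi f$ for $v$, the normal part of $w$ being then determined algebraically. With
\[
\Phi(\xi)=\xi_1\xi_2\xi_3-\tfrac13\sum c_k\xi_k^3,\qquad
p(x,\xi)=(1-4c_1c_2c_3)\xi_1\xi_2\xi_3+\sum c_k\xi_k^3,
\]
the symbol of this system is the Hessian $\Phi''(\xi)$. Moreover $\det\Phi''=2p$ and $\pi(\xi\otimes\xi)=\Phi'(\xi)$. We call the parts of $\{p=0\}$ near the lines through $(0,1,-1)$, $(-1,0,1)$, $(-1,1,0)$ the \textbf{sides} $1$, $2$, $3$.

\subsection{Formal operators}

A \textbf{formal operator} is a formal sum $\sum_{n\le n'}a_n(x,\xi)$ of real smooth symbols on an open cone, with $a_n(x,t\xi)=t^na_n(x,\xi)$ for all $t\ne0$. Here $\xi$ stands for $\partial$, and composition is given by the usual formula. Off $\{p=0\}$ the operator $L$ has a formal inverse whose denominators are powers of $p$.

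Near side $k$ the symbol of $L$ has corank one. Border it by one row and one column, independent of $u$, to make it invertible, as in a Grushin problem~\cite{SZ}. Inverting gives formal operators $G_k,U_k,\Sigma_k,P_k$, of orders $0,2,-1,1$, and $\Gamma_k$, with $LU_k=\Gamma_kP_k$ and $LG_k=1-\Gamma_k\Sigma_k$. Thus
\begin{equation}\label{eq:red}
L(G_kf+U_k\psi)=f\quad\text{whenever}\quad P_k\psi=\Sigma_kf.
\end{equation}
The operator $P_k$ is scalar, and its principal symbol $p_k$ is a nonvanishing multiple of $p$. The principal symbol $\nn(x,\xi)$ of $U_k$ is a normal vector. On $\{p=0\}$ the principal symbol of $\Sigma_k$ annihilates all tensors $\xi\odot v$. For $u_*$ and $\xi_k=0$, the kernel is given by $(v_k,v_i,v_j)=(0,\xi_i,-\xi_j)$. So we can normalize to have there
\begin{equation}\label{eq:model}
\nn=\xi_i^2\,\partial_i^2u_*-\xi_j^2\,\partial_j^2u_*,\qquad
\Sigma_kf=\tfrac12(f_{ki}/\xi_i-f_{kj}/\xi_j),\qquad dp_k=d\xi_k .
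\end{equation}
We put $S(x,\xi)=-|\nn|^2\,\xi\otimes\xi$.

\subsection{Resonant triads}

A \textbf{triad} at $x$ consists of covectors $\xi^k$ on side $k$ with $\xi^3=\xi^1+\xi^2$. The triads with given $(x,\xi^3)$ form a curve. Let $\mathsf E$ be a nonzero homogeneous vector field tangent to these curves. For $(\xi^1,\xi^2)$ near a triad, and $\nn^k=\nn(x,\xi^k)$, define
\begin{gather*}
q_3=-2(\nn^1\cdot\nn^2)\,\Sigma_3(\xi^1\odot\xi^2),\\
q_1=2(\nn^3\cdot\nn^2)\,\Sigma_1(\xi^3\odot\xi^2),\qquad
q_2=2(\nn^3\cdot\nn^1)\,\Sigma_2(\xi^3\odot\xi^1),
\end{gather*}
where $\Sigma_k$ means the principal symbol at $\xi^k$. For $u_*$ the triads are $\xi^1=(0,t_2,-t_3)$, $\xi^2=(-t_1,0,t_3)$, and \eqref{eq:model} gives
\begin{equation}\label{eq:q}
q_1=t_1^5,\qquad q_2=t_2^5,\qquad q_3=-t_3^5,\qquad \mathsf E=\partial_{t_3}.
\end{equation}

\section{Analytic preliminaries}\label{sec:an}

\subsection{Scales and backgrounds}

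One step of the construction depends on a large parameter $\tau$ and an integer $N\ge N_0$. For a large numerical constant $b_0$ put
\begin{gather*}
d=\tau^{-10},\quad \delta=d^{\,b_0},\quad \kappa=\delta^{-b_0},\quad \nu=\kappa^3,\quad \Lambda=\kappa^4,\\
h=\kappa^{-6},\quad \tau_+=\kappa^{10}=\tau^b,\quad a=\tau^{-N}.
\end{gather*}
Exponents called $C_0$ are numerical and do not depend on $b_0$. Exponents called $C$ may depend on $b_0$ but not on $N$. Multiplicative constants may depend on $N$ but not on $\tau$.

Every nonlinear iteration within a step is stopped after $n_0=100b^2$ rounds. Hence only harmonics up to some order $M_0=M_0(n_0)$ will occur. We fix $0<\epsilon_0<1/(100M_0)$ small and a large numerical integer $K$. Then we choose $\Omega$ and $\epsilon>0$ small, and finally $N_0$ large.

A \textbf{background} is a map $u$ equal to $u_*$ outside $B_1$ with
\begin{equation}\label{eq:bg}
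\|u-u_*\|_{C^K}\le\epsilon,\qquad \|u-u_*\|_{C^{K+n}}\le C_n'\tau^{n/b}\quad(n\ge1).
\end{equation}
The sequence $C_n'$ is fixed, and all estimates are uniform over backgrounds.

For small $\eta\in\R^3$ let $y_1^\eta,y_2^\eta$ solve $p(x,dy)=0$ with
\begin{align*}
y_1^\eta&=(1+\eta_1)x_2-x_3&&\text{for }x_1\le-1,\\
y_2^\eta&=x_3-(1+\eta_2)x_1+\eta_3\sin^2x_3&&\text{for }x_2\le-1.
\end{align*}
These solutions are global, since outside $B_1$ the rays are parallel to a coordinate axis. Everything defined from them depends on $\eta$. We omit $\eta$ when it is zero or understood. Put
\[
X_i=\partial_\xi p_i(x,dy_i),\qquad \phi=y_2+\tfrac12\epsilon_0y_2^2 .
\]
Then $X_i$ is close to $\partial_i$ and $X_iy_i=0$. Up to a nonvanishing factor,
\begin{equation}\label{eq:factor}
p(x,t\,dy_1+t'd\phi)=tt'(t-\kk_*t'),
\end{equation}
where $\kk_*$ is $C^1$-close to $1+\epsilon_0y_2$. Let $Y(x,r)$ be the point where the $X_1$-ray through $x$ meets $\{y_2=r\}$. For $|r|<2$ put
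\[
\kk(x,r)=\kk_*(Y(x,r)),\qquad \Psi(x,r)=\int_0^r\kk(x,r')\,dr'.
\]
For fixed $r$ both are constant along $X_1$. Since $\epsilon\ll\epsilon_0$, the difference $\kk-\kk_*$ is a nonvanishing multiple of $r-y_2$ for $|y_2|\le1$. Finally, let $Y_1(x)=Y(x,0)$, and let $Y_2(x)$ be the point where the $X_2$-ray through $x$ meets $\{y_1=0\}$.

\subsection{Profiles}

The \textbf{pumps} are indexed by $l\in\Z/46$, and we put $\sigma_l=l/46$. The \textbf{sweeps} are indexed by $\fs=(j,l,\alpha,\pm)$ with $0\le j\le9$ and $\alpha\in\{0,\dots,R\}^3$. The integer $R=R(N)$ is chosen in Lemma~\ref{lem:const}. Put $\gamma_\fs=\sigma_l+2\delta$ for the sign $+$, and $\gamma_\fs=\sigma_l+\frac1{92}$ for the sign $-$.

We use two fast variables. The first, $\rho$, runs over a circle made of one arc of length $4$ for each sweep. The second is $\sigma\in\R/\Z$. A function of $(x,\rho,\sigma)$ is \textbf{realized} on $\R^3$ by substituting $\rho=\nu y_1-y_2$ and $\sigma=y_2/d$. Differentiation then corresponds to
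\[
\nabla=\nu\,dy_1\,\partial_\rho+D,\qquad D=\partial_x+dy_2\,(d^{-1}\partial_\sigma-\partial_\rho).
\]
We let $L$ and $Q$ act through $\nabla$. When $\rho+y_2$ lies on the arc of a sweep, we denote its coordinate there by $r\in(-2,2)$, identify $\rho$ with $r-y_2$, and put $\gamma=\sigma+\rho/d$. Then $D$ is the $x$-derivative at fixed $(r,\gamma)$. Define
\[
\mathcal U_1=\bigcup_\fs\{|r|\le1,\ \gamma-\gamma_\fs\in[0,\delta]+\Z\},\qquad
\mathcal U_2=\bigcup_l\{|y_2|\le1,\ \sigma-\sigma_l\in[0,\delta]+\Z\}.
\]
By the choice of $\gamma_\fs$,
\begin{equation}\label{eq:gap}
|\rho|\ge\delta d\quad\text{on }\mathcal U_1\cap\mathcal U_2 .
\end{equation}

\begin{definition}
A function $f(x,\rho,\sigma)$ has \textbf{size} $M$ if all its derivatives satisfy
\[
|\partial_x^n\partial_\rho^{n'}\partial_\sigma^{n''}f|\lesssim M\tau^{|n|}(\delta d)^{-n'}\delta^{-n''}
\]
locally uniformly in $x$. We say that the three derivatives \textbf{cost} $\tau$, $(\delta d)^{-1}$ and $\delta^{-1}$. The function is \textbf{moderate} if it has size $\tau^C$, \textbf{negligible} if it has size $\tau^{-n}$ for all $n$, and \textbf{slow} if it depends only on $x$. A \textbf{profile} is a formal sum
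\[
F=\sum_{|m_1|,|m_2|\le M_0}F_m(x,\rho,\sigma)\,e^{im_1\kappa\Psi+im_2\Lambda\phi},
\]
where $F_m$ is supported in $\mathcal U_i$ whenever $m_i\ne0$. Its size is that of its amplitudes $F_m$. Its \textbf{mean} $\langle F\rangle$ is the average of $F_0$ over $(\rho,\sigma)$.
\end{definition}

The support conditions are preserved by products and by $\nabla$, and sizes multiply. Norms and Lipschitz constants of maps refer to sizes. Identities are understood modulo negligible terms. Series whose terms decrease by powers of $\tau$ are summed asymptotically, and only finitely many terms are needed at each step. By interpolation, a moderate slow function bounded by $\tau^{-n}$ on a ball has size $\tau^{1-n}$ there. A fixed linear extension operator extends it with the same size.

\subsection{The linearized equation on profiles}

We call a function \textbf{causal} for $X_i$ if it vanishes for $x_i\le-4$.

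\begin{lemma}\label{lem:transport}
Let $\varpi$ be slow of size $1$. Then $X_i\cdot\nabla+\varpi$ has a bounded inverse on causal profiles. For $i=2$, the inverse gains a factor $\nu^{-1}$ on terms with $m_1=0$ and zero $\rho$-average.
\end{lemma}

\begin{proof}
Let $i=1$. If $m_2\ne0$, the term $im_2\Lambda X_1\phi$ dominates, and a geometric series gives a local inverse. If $m_2=0$, the operator acts on the amplitude as $X_1\cdot D+\varpi$. After division by $X_1y_2$, its flow is the product of a flow in $x$ and a translation in $(\rho,\sigma)$. Integration along this flow preserves sizes. It also preserves $\mathcal U_1$, because $r$ and $\gamma$ are invariant.

Let $i=2$. If $m_1\neq0$, or if the $\rho$-average vanishes, the term $(X_2y_1)\nu\partial_\rho$ dominates and we use a geometric series. Here, for $m_1\ne0$, the operator $\nu\partial_\rho$ acts on amplitudes as $im_1\Lambda\kk+\nu\partial_\rho$, which has a local inverse of norm $O(\Lambda^{-1})$. The remaining amplitudes do not depend on $\rho$, and we integrate along $X_2$ at fixed $\sigma$.
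\end{proof}

Formal operators act on oscillating functions by the WKB expansion. Suppose that $\nabla=\xi^0\Theta+D'$ on a space of amplitudes, where $\xi^0$ is closed and $\Theta$ is invertible and commutes with $D'$ and with the coefficients. An operator of order $n$ then acts as a series in the powers $\Theta^{n-n'}$, $n'\ge0$. The term with index $n'$ contains at most $n'$ derivatives $D'$ of $\xi^0$ and of the amplitude. If $\Theta^{-1}D'$ is small, the series is asymptotic and respects composition. Two such descriptions of the same function give the same result, by re-expansion of the Taylor series of the symbols. If $\xi^0(x)$ is a multiple of $dy_i$, then
\begin{equation}\label{eq:wkb}
P_i=X_i\cdot\nabla+\varpi+O(\Theta^{-1}D'^2)
\end{equation}
with $\varpi$ slow of size $1$. Fix $\chi\in C_c^\infty(B_3)$ equal to $1$ on $B_2$.

\begin{proposition}\label{pr:solver}
There is a linear operator $\cG$ on profiles, of norm $O(\tau^C)$, with
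\[
L\cG F=F-\langle F\rangle\ \text{ on }B_2,\qquad \langle\cG F\rangle=0 .
\]
It preserves each harmonic $m$, commutes with complex conjugation and vanishes on slow functions. Its formula is invariant under translations of $\sigma$ and permutations of the arcs.
\end{proposition}

\begin{proof}
We split $F-\langle F\rangle$ into four kinds of terms.

(a) $m_1m_2\ne0$. Take $\Theta=i\Lambda$, so that $\xi^0=m_1\kk\,dy_1+m_2\,d\phi+O(\nu^{-1})$. By \eqref{eq:factor}, $|p(x,\xi^0)|\gtrsim\delta d$ on the support. This follows from the choice of $\epsilon_0$ if $m_1\ne m_2$, and from \eqref{eq:gap} if $m_1=m_2$. Apply the formal inverse of $L$. Successive terms gain $(\delta d)^{-C_0}\kappa^{-1}$. When $m_1=m_2$, the denominator is a nonvanishing multiple of $\rho$ plus $O(\nu^{-1})$. Hence $x$-derivatives at fixed $\rho$ still cost only $\tau$.

In the other cases we put $\cG=G_i+U_iP_i^{-1}\chi\Sigma_i$, as in \eqref{eq:red}. The causal inverse $P_i^{-1}$ exists and is unique by Lemma~\ref{lem:transport} and a geometric series, once the last term of \eqref{eq:wkb} is shown to be small.

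(b) $m_2=0$, and either $m_1\ne0$ or the $\rho$-average vanishes. Take $i=1$, $\xi^0=dy_1$, $\Theta=\nu\partial_\rho$ and $D'=D$. The last term has norm $O(\kappa^2/\Lambda)$ if $m_1\ne0$, and $O((\delta d)^{-2}/\nu)$ if $m_1=0$.

(c) $m_1=0\ne m_2$. Take $i=2$, $\xi^0=d\phi$ and $\Theta=im_2\Lambda$. On amplitudes independent of $\rho$ the last term has norm $O((\delta d)^{-2}/\Lambda)$. On amplitudes with zero $\rho$-average it has norm $O(\nu(\delta d)^{-2}/\kappa)$, and Lemma~\ref{lem:transport} removes the factor $\nu$.

(d) $m=0$, with amplitude independent of $\rho$ and of zero $\sigma$-average. Take $i=2$, $\xi^0=dy_2$ and $\Theta=d^{-1}\partial_\sigma$. The last term has norm $O(d\tau^2)$.
\end{proof}

\section{Construction of the embedding}\label{sec:it}

\subsection{The waves}

To the indices $(j,l)$ we attach the parameter
\begin{equation}\label{eq:eta}
\eta=h\bigl(j,\ \cos(2\pi l/23),\ (-1)^l\bigr).
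\end{equation}
The pumps only use its last two entries. Each $\eta$ has its own fast coordinates
\[
\rho^\eta=\rho+\nu(y_1^\eta-y_1)-(y_2^\eta-y_2),\qquad \sigma^\eta=\sigma+(y_2^\eta-y_2)/d .
\]
In them $\nabla$ has the same form as before, with $y_i^\eta$ in place of $y_i$, and means are unchanged. Fix a nonzero real $\beta\in C_c^\infty(0,1)$, and a real $\chi_0\in C_c^\infty(B_{1/4})$ equal to $1$ on $B_{1/8}$. In the coordinates belonging to $\eta$, put
\begin{align*}
\psi_\fs&=(1-P_1^{-1}\chi P_1)\Bigl[(\chi_0A_\fs)(Y)\,\beta\Bigl(\frac{\gamma-\gamma_\fs}\delta\Bigr)\vartheta_1\,e^{i\kappa\Psi}\Bigr],\\
\psi_l&=(1-P_2^{-1}\chi P_2)\Bigl[(\chi_0A_l)(Y_2)\,\beta\Bigl(\frac{\sigma-\sigma_l}\delta\Bigr)\vartheta_2\,e^{i\Lambda\phi}\Bigr].
\end{align*}
The factors $\beta$ are extended $1$-periodically in $\gamma$ and $\sigma$. The functions $\vartheta_i>0$ solve $X_i\vartheta_i+\varpi\vartheta_i=0$, with $\varpi$ from \eqref{eq:wkb}, and equal $1$ at $Y$ and $Y_2$ respectively. The expressions in square brackets are the leading terms, up to relative errors $O(\kappa^{-1})$.

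Since $\Lambda h$ and $\nu h/(\delta d)$ are small, these waves are also profiles for $\eta=0$. By uniqueness, $P_i^{-1}$ may be computed in either system of coordinates. The profile
\[
V=2\Re\Bigl(a^2\sum_\fs U_1\psi_\fs+a\sum_lU_2\psi_l\Bigr)
\]
satisfies $LV=0$ on $B_2$. Different sweeps have disjoint supports, and so do different pumps. Sweeps and pumps meet only over $B_1$.

A \textbf{control} is a family $\ff=(f_{jl},f_j',f_l'')$ of real slow functions. It determines the amplitudes
\[
A_{(j,l,\alpha,+)}=(1+f_{jl})e^{i\tau\alpha\cdot Y},\qquad
A_{(j,l,\alpha,-)}=(1+f_{jl\alpha})e^{i\tau\alpha\cdot Y},\qquad A_l=1+a^4f''_l ,
\]
where $f_{jl\alpha}$ is constructed from $f_{jl}$ in Lemma~\ref{lem:const}. In addition, the amplitude of the sweep $(j,0,0,+)$ is multiplied by $1+a^2f_j'(Y_1)$.

\subsection{The mean metric}

Call a profile \textbf{small} if it has size $\tau^{-N/3b}$. For small slow $w$ and small $\ff$ and $H$, let $W=W(w,\ff,H)$ be the $n_0$-th Picard iterate for
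\[
W=w+V-\cG\bigl(Q(W,W)+H\bigr).
\]
Each round gains $\tau^{-N/4b}$. So on $B_2$, up to size $\tau^{-20bN}$,
\begin{equation}\label{eq:metric}
Q(u+W,u+W)+H=Q(u,u)+Lw+\langle Q(W,W)+H\rangle .
\end{equation}
For $H=0$, let $T_{nn'}(w,\ff)$ be the part of $\langle Q(W,W)\rangle$ of degree $n$ in the sweeps and $n'$ in the pumps. It has size $a^{2n+n'}\tau^C$ and vanishes unless $n$ and $n'$ are even. Also $T_{00}=Q(w,w)$. We want $f_{jl}$ to act through $T_{22}$, so we cancel its effect on the larger term $T_{20}$.

\begin{lemma}\label{lem:const}
One can choose $R$, and polynomial maps $f_{jl}\mapsto f_{jl\alpha}$ which are bounded, vanish at $0$ and do not depend on $(j,l)$, with the following property. For $f'=0$, the Lipschitz constant of $T_{20}(w,\ff)$ in the $f_{jl}$ is $O(a^7\tau^C)$.
\end{lemma}

\begin{proof}
The part of $W$ which is linear in one sweep and contains no pump is a sum of terms $a^2(-2\cG Q(w,\cdot))^nU_1\psi_\fs$ and their conjugates. Functions of $Y$ commute with integration along $X_1$, and $A_\fs(Y^\eta)$ can be Taylor expanded at $Y$. Truncate all series at relative accuracy $a^3$. This part of $W$ then becomes a differential operator applied to $A_\fs$. Its order, which we call $R/2$, depends only on $N$. Up to translation of the fast variables, the operator does not depend on $\alpha$ or on the sign. Hence, to this accuracy, $T_{20}$ depends only on the $R$-jets along $Y=Y'$ of the kernels
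\[
\sum_{\alpha,\pm}A_{(j,l,\alpha,\pm)}(Y)\,\overline{A_{(j,l,\alpha,\pm)}(Y')} .
\]
By the Vandermonde determinant, the $R$-jet of any kernel is that of a sum $\sum_\alpha g_\alpha(Y)e^{i\tau\alpha\cdot(Y-Y')}$. If derivatives of the kernel cost $\tau$, the $g_\alpha$ have the same size as the kernel. For a Hermitian kernel, $f_{jl\alpha}=g_\alpha/2$ changes the jets above by this kernel to first order. Thus $n_0$ Picard iterations keep the jets fixed up to terms of degree at least $n_0$ in $f_{jl}$.
\end{proof}

Define
\begin{equation}\label{eq:T}
T(w)=\sum_{n>0}T_{0n}(w,0)+T_{20}(w,0)+T_{22}(0,0).
\end{equation}
Here we truncate all series with error $a^8$, so that $T$ is a definite finite formula. Let $a^6\cK\ff$ be the linearization of $(T_{02}+T_{20}+T_{22})(0,\ff)$ at $\ff=0$, omitting the dependence of $T_{20}$ on the $f_{jl}$. The following statement is proved in Section~\ref{sec:end}.

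\begin{proposition}\label{pr:inverse}
For every slow symmetric tensor $E$ of size $1$ there are a moderate slow map $w'$ and a moderate control $\ff$, linear in $E$, such that $Lw'+\cK\ff=E$ on $\Omega$.
\end{proposition}

\begin{remark}\label{rem:cost}
If derivatives of $w$ cost only $\tau^{1/b}$, the same is true of $T(w)$. Indeed, by \eqref{eq:bg}, $x$-derivatives cost $\tau^{1/b}$ on all data other than $e^{i\tau\alpha\cdot Y}$. This factor commutes with integration along $X_1$, can be pulled through differential operators, and cancels against its conjugate.
\end{remark}

\subsection{Compensating for the next step}

Let $w$ be slow, of size $\tau^{-N/2b}$, and suppose that $u_+=u+w$ is a background for $\tau_+$. Let $N_+\in\{N,N+1\}$ and $a_+=\tau_+^{-N_+}$, and let $T_+$ be the map \eqref{eq:T} for $(u_+,\tau_+,N_+)$.

\begin{lemma}\label{lem:next}
There is a polynomial map $\widehat T_+$ on profiles of size at most $1$, of degree bounded in terms of $n_0$, which becomes $T_+$ after realization. Its size and Lipschitz constant are $O(a_+^2\tau_+^C)$.
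\end{lemma}

\begin{proof}
The last term of \eqref{eq:T} does not depend on the argument, and by Remark~\ref{rem:cost} it is slow for $\tau$. The other terms involve only pumps or only sweeps. For pumps, use $\sigma_+$ as the fast variable. For sweeps, use $(r_+,\gamma_+)$.

These terms are then composed of products, $x$-derivatives, operations in the new fast variables, and causal inverses of $X_i^++\varpi_+$ acting in $x$ alone. The $x$-derivatives of all coefficients cost $\tau$. Each of these operations acts on profiles depending on the new fast variables as parameters. An $x$-derivative becomes $\nabla$, which costs less than $\tau_+$. The causal inverses are bounded by Lemma~\ref{lem:transport} and a geometric series, because $X_i^+-X_i$ has size $\tau^{C-N/2b}$. They commute with realization by uniqueness for transport equations. Hence the estimates of Proposition~\ref{pr:solver} for the next step hold with profiles in place of slow functions.
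\end{proof}

\subsection{The iteration}

Fix a Schwartz mollifier whose Fourier transform is $1$ near $0$. Fix $\chi_1,\chi_2\in C_c^\infty(B_1)$ with $\chi_1=1$ on $\Omega$ and $\chi_2=1$ near the support of $\chi_1$. A \textbf{state} at $(\tau,N)$ consists of a background $u$ and a map $w$ such that
\begin{equation}\label{eq:state}
|Q(u+w,u+w)+T(w)-g|\le a^7\quad\text{on }\Omega .
\end{equation}
We require $w$ to be $\chi_2$ times the mollification, at scale $\tau^{-1}$, of a map bounded by $\tau^{-N/2b}$. In particular,
\begin{equation}\label{eq:w}
\|w\|_{C^n}\le C_n''\tau^{n-N/2b}
\end{equation}
with universal constants $C_n''$.

\begin{proposition}\label{pr:step}
For each $N\ge N_0$ there is $\tau(N)$, uniform over the family of metrics, with the following property. Let $(u,w)$ be a state at $(\tau,N)$ with $\tau\ge\tau(N)$, and let $u+w$ be a background for $\tau_+$. Then for $N_+\in\{N,N+1\}$ there is a state $(u+w,w_+)$ at $(\tau_+,N_+)$.
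\end{proposition}

\begin{proof}
Let $W=W(w+a^6w',\ff,a^7H')$ with $w',\ff,H'$ small. By \eqref{eq:metric},
\[
Q(u+W,u+W)+a^7H'=Q(u+w,u+w)+T(w)+a^6(Lw'+\cK\ff+\mathcal N),
\]
where $\mathcal N=\mathcal N(w',\ff,H')$ is slow. By Lemma~\ref{lem:const} and the sizes of the $T_{nn'}$, every term of $\mathcal N$ contains a factor $a$, a factor $w$, or two factors $\ff$. Hence $\mathcal N(0)$ has size $\tau^{C-N/2b}$, and $\mathcal N$ has Lipschitz constant $O(\tau^{C-N/3b})$.

By \eqref{eq:state}, the tensor $E=a^{-6}(g-Q(u+w,u+w)-T(w))$ has size $a\tau$ on $\Omega$. Consider the equations
\[
Lw'+\cK\ff=E-\mathcal N\ \text{ on }\Omega,\qquad H'=a^{-7}\,\widehat T_+\bigl(\chi_1(W-w)\bigr).
\]
By Proposition~\ref{pr:inverse} and Lemma~\ref{lem:next}, they define a map which preserves small $(w',\ff,H')$ and contracts by $\tau^{-N/4b}$. After $n_0$ iterations and realization,
\[
Q(u+W,u+W)+T_+\bigl(\chi_1(W-w)\bigr)=g+O(a_+^8)\quad\text{on }\Omega .
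\]
The map $\chi_1(W-w)$ is $O(a\tau^C)$, which is less than $\tau_+^{-N_+/2b}$. Its derivatives cost $\Lambda=\tau_+^{2/5}$. So mollifying it at scale $\tau_+^{-1}$ and multiplying by $\chi_2$ changes it by a negligible amount in every $C^n$. The result is $w_+$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:precise}]
For $u=u_*$ the system $\pi L$ has constant coefficients and determinant $2\partial_1\partial_2\partial_3$. By Cramer's rule, $L$ has a right inverse on $B_1$ with a fixed loss of derivatives. By Remark~\ref{rem:cost}, Picard iteration gives $w$, supported where $\chi_2=1$, with $Lw+Q(w,w)+T(w)=O(a^8)$ on $\Omega$. It is $O(a^2\tau^C)$ and its derivatives cost $\tau^{1/b}$. After mollification we get \eqref{eq:state} for $g_0$, with strict inequality, at $(\tau_0,N_0)$ for any large $\tau_0$. Fix such a $\tau_0$. The same pair is a state for every $g$ close enough to $g_0$.

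Put $\tau_{k+1}=\tau_k^b$. Choose $N_k\to\infty$, with increments $0$ or $1$, so slowly that $\tau_k\ge\tau(N_k)$. Proposition~\ref{pr:step} gives states $(u_k,w_k)$ with $u_{k+1}=u_k+w_k$. Indeed, \eqref{eq:w} gives $\|w_k\|_{C^{K+n}}\le C''_{K+n}\tau_k^{n-1}$. So \eqref{eq:bg} holds at every step, with $C_n'=C''_{K+n}$, if $\tau_0$ is large.

Since $N_k\to\infty$, \eqref{eq:w} shows that $u_k$ converges in $C^\infty$. The terms $T(w_k)$ tend to zero uniformly. By \eqref{eq:state}, the limit induces $g$ on $\Omega$.
\end{proof}

\section{The near-resonant interaction}\label{sec:int}

\subsection{The effect of a triad}

We compute $\cK$ by pairing it with real test tensors $\theta$. They are supported in $B_1$ and bounded, and their derivatives cost $\tau^2$. Put $s(x,\xi)=\theta(S(x,\xi))$.

Let $\lambda=i\Lambda$. In this section we multiply each operator of order $n$, including the derivatives in $Q$, by $\lambda^{-n}$. This only multiplies each $T_{nn'}$ by an even power of $\lambda$. Weyl symbols are now real series in $\lambda^{-1}$. Taking adjoints replaces $\lambda$ by $-\lambda$, and the product of $\sa$ and $\sa'$ is
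\[
\sa\sa'+(2\lambda)^{-1}\{\sa,\sa'\}+\cdots,\qquad \{\sa,\sa'\}=\partial_\xi\sa\cdot\partial_x\sa'-\partial_x\sa\cdot\partial_\xi\sa'.
\]
Let $p_k+\lambda^{-1}p_k'+\cdots$ be the symbol of $P_k$. Near side $i=1,2$, let $\mu_i(x,\xi)$ solve
\begin{equation}\label{eq:mu}
-\{p_i,\mu_i\}+2p_i'\mu_i=s,\qquad \mu_i=0\ \text{ for }x_i\ge1 .
\end{equation}
It is homogeneous of degree $6$. Put
\[
\mu_3(x,\xi^1,\xi^2)=\bigl(q_1\mu_1(x,\xi^1)+q_2\mu_2(x,\xi^2)\bigr)/q_3,\qquad
\Delta(x,\xi)=p_3(x,\xi+d\phi).
\]
Inside Poisson brackets $\mu_3$ means $\mu_3(x,\xi,d\phi)$. At the triad $\xi^1=\kk_*dy_1$, $\xi^2=d\phi$ belonging to the parameter $\eta$, define
\begin{align}
\mathcal X\mu_3&=\{\Delta,\mu_3\}+c\,dy_2\cdot(\partial_{\xi^1}-\partial_{\xi^2})\mu_3,\qquad c=\{p_1,\Delta\}/\{p_1,y_2\},\label{eq:X}\\
J(x,\eta)&=s(x,\xi^3)+\mathcal X\mu_3-2p_3'\mu_3 .\notag
\end{align}
The vector $\mathcal X$ moves $(x,\xi^3)$ by the Hamiltonian field of $p_3$. With $X_3=\partial_\xi p_3$, it moves $\xi^2$ by $\phi''X_3-c\,dy_2$, which preserves $p_2=0$. It preserves $p_1=0$ by the choice of $c$. So $\mathcal X$ is tangent to the manifold of triads.

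\subsection{One sweep and one pump}

By disjointness of supports, $\int\theta(T_{22}(0,\ff))\,dx$ is a sum over pairs consisting of a sweep $\fs=(j,l,\alpha,\pm)$ and a pump $l'$. Take $A_{l'}=1$ and write the term of one pair as $2a^6\mathcal I$. It is a Hermitian form in $A_\fs$. We regard it as a function of the parameters $\eta$ of the sweep and $\eta'$ of the pump, both $O(h)$. Apart from these, it depends on $j,l,l'$ only through $l'-l$. When $l'=l$ we set $\eta'=\eta$.

\begin{lemma}\label{lem:pair}
Let $A_\fs$ have size $1$. If the sign is $+$ and $l'=l$, then
\[
\mathcal I=d^{-1}\int|A_\fs(x)|^2\,\mathsf w(x,\eta)J(x,\eta)\,dx+O(\delta d^{-C_0}),
\]
where $\mathsf w$ is a smooth weight, bounded below by a positive constant on $B_{1/20}$. Otherwise $\mathcal I=O(\delta d^{-C_0})$. Both estimates may be differentiated ten times in the parameters.
\end{lemma}

\begin{proof}
\textbf{Step 1: the quartic terms.} Let $\psi_1,\psi_2$ be the two waves and $u_i=U_i\psi_i$. The relevant quadratic and cubic parts of $W$ are
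\begin{gather*}
u_3=-2\cG Q(u_1,u_2),\quad u_4=-2\cG Q(u_1,\bar u_2),\quad u_{0i}=-2\cG Q(u_i,\bar u_i),\\
u_1'=-2\cG\bigl(Q(u_3,\bar u_2)+Q(u_4,u_2)+Q(u_{02},u_1)\bigr),\\
u_2'=-2\cG\bigl(Q(u_3,\bar u_1)+Q(\bar u_4,u_1)+Q(u_{01},u_2)\bigr).
\end{gather*}
Then $\mathcal I$ is the pairing of $\theta$ with the mean of
\[
Q(u_3,\bar u_3)+Q(u_4,\bar u_4)+Q(u_{01},u_{02})+2\Re Q(u_1',\bar u_1)+2\Re Q(u_2',\bar u_2).
\]
The function $Q(u_1,\bar u_1)$ is periodic in $\gamma$, and its $r$-derivatives at fixed $\gamma$ cost $\tau\ll d^{-1}$. By integration by parts, its $\rho$-average is independent of $\sigma$. Hence $u_{01}$ has zero $\rho$-average. The pump does not depend on $\rho$, so all terms containing $u_{01}$ drop out.

\textbf{Step 2: removing the transport inverses.} Let $(\cdot,\cdot)$ be the Hermitian product given by averaging and integrating in $x$. Define $\mathsf S$ by
\[
(\mathsf S\psi',\psi)=\int\theta\bigl(\langle Q(U_k\psi',\overline{U_k\psi})\rangle\bigr)\,dx .
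\]
Its principal symbol is $s$. Solving \eqref{eq:mu} and its lower-order analogues gives formal operators $M_i$, with principal symbols $\mu_i$, such that $\lambda(M_iP_i-P_i^*M_i)=\mathsf S$. If $\psi'$ is the causal solution of $P_i\psi'=F$ with $F$ supported over $B_1$, then
\[
(\mathsf S\psi',\psi_i)=\lambda(M_iF,\psi_i),
\]
because $M_i\psi'$ is supported over $B_2$, where $P_i\psi_i=0$. Apply this to $u_1'$ and $u_2'$.

After integration by parts, $\mathcal I=(\mathsf C\psi_1,\psi_1)$ for a self-adjoint operator $\mathsf C$ whose coefficients contain the pump. Derivatives of its symbol cost $(\delta d)^{-C_0}$. Its term of order $\lambda$ is imaginary before the real part is taken, and so disappears. If $\mathsf C_0$ is the term of order one, the WKB expansion gives
\begin{equation}\label{eq:C0}
\mathcal I=\int\langle\mathsf C_0(x,\kk\,dy_1)I_1\rangle\,dx+O((\delta d)^{-C_0}\kappa^{-1}).
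\end{equation}
Here $I_i$ is the squared modulus of the leading term of $\psi_i$. We compute in the fast coordinates of the sweep, with each wave written using its own phase. Then no oscillating exponential remains, and parameter derivatives cost at most $(\delta d)^{-C_0}$. So \eqref{eq:C0} may be differentiated.

\textbf{Step 3: the symbol $\mathsf C_0$.} To leading order, $Q(u_{02},u_1)$ is $\lambda^{-1}$ times a tensor $\xi\odot v$. Since $\Sigma_1$ annihilates it on $\{p_1=0\}$, it does not contribute to \eqref{eq:C0}. Poles come only from
\[
\psi_3=-2P_3^{-1}\Sigma_3Q(u_1,u_2).
\]
Up to multiples of $I_2/\Delta$, the terms containing it are $(\mathsf S\psi_3,\psi_3)+2\Re\lambda(\psi_3,\psi_3')$. Here $\psi_3'$ is bilinear in $\psi_1,\psi_2$, with principal symbol $q_1\mu_1+q_2\mu_2=q_3\mu_3$.

Let $A+\lambda^{-1}A'+\cdots$ be the full amplitude of the pump; its coefficients are real. Let $\sa+\lambda^{-1}\sa_1+\cdots$ be the symbol of $\psi_1\mapsto e^{-\lambda\phi}P_3\psi_3$. Then $\sa=q_3A$ and, modulo smooth multiples of $A$,
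\[
\sa_1=(\partial_{\xi^2}-\tfrac12\partial_{\xi^1})q_3\cdot\nabla A+q_3A' .
\]
The symbols $\sa',\sa_1'$ of $\psi_1\mapsto e^{-\lambda\phi}\psi_3'$ are obtained by replacing $q_3$ by $q_3\mu_3$. The product rule shows that $2\Re\lambda(\psi_3,\psi_3')$ contributes
\[
\{\sa',\Delta^{-1}\}\sa+\sa'\{\Delta^{-1},\sa\}
+\frac{\{\sa',\sa\}+2\sa'\sa_1-2\sa_1'\sa}\Delta-\frac{2\sa\sa'p_3'}{\Delta^2}.
\]
Substituting $\sa'=\mu_3\sa$, we obtain
\begin{multline}\label{eq:symbol}
\mathsf C_0=\frac{q_3^2I_2}{\Delta^2}\bigl(s(x,\xi+d\phi)+\{\Delta,\mu_3\}-2p_3'\mu_3\bigr)\\
+\frac{q_3^2}\Delta\nabla I_2\cdot(\partial_{\xi^1}-\partial_{\xi^2})\mu_3+\frac{g_1I_2}\Delta+g_2\cdot\nabla I_2 .
\end{multline}
The functions $g_1,g_2$ of $(x,\xi)$ are smooth and $O(\tau^{C_0})$. They absorb all remaining terms.

\textbf{Step 4: averaging.} Use the variables $\gamma=\gamma^\eta\in\R$ and $\sigma=\sigma^{\eta'}$. The Jacobian is $d$, and $\Delta$ is a nonvanishing multiple of
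\[
\rho^\eta=d\cdot(\gamma-\sigma)+y_2^{\eta'}-y_2^\eta .
\]
The support of $I_1I_2$ lies in $O(d^{-1})$ squares of side $\delta$. On a square with $|\gamma-\sigma|\ge\frac1{100}$, the integrand and its first ten parameter derivatives are $O(\delta^{-1}d^{-C_0})$. These squares contribute $O(\delta d^{-C_0})$ in total.

One further square occurs when the sign is $+$ and $l'=l$. On it write $\sigma=\sigma_l+\delta t$ and $\gamma=\sigma_l+\delta t'$. The curve $(x,\kk\,dy_1)$ over an $X_1$-ray is a bicharacteristic, and $\Delta$ vanishes on it at $y_2=r$. Thus $\Delta=-c\,\delta d\,(t'-t)$ to leading order, with $c$ as in \eqref{eq:X}. Freezing the smooth factors at $r=y_2$, and dropping the last two terms of \eqref{eq:symbol}, costs $O(\delta\tau^{C_0})$. Finally,
\[
\iint\frac{(\beta^2)'(t)\,\beta^2(t'-2)}{t'-t}\,dt\,dt'=-\iint\frac{\beta^2(t)\,\beta^2(t'-2)}{(t'-t)^2}\,dt\,dt' .
\]
So the first two terms of \eqref{eq:symbol} combine into $J$. The weight $\mathsf w$ is a positive constant times $(q_3\vartheta_2\,\chi_0\,\chi_0(Y_2)/c)^2$.
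\end{proof}

\subsection{Finite differences}

Call a functional of $\theta$, linear in some slow data of size $1$, \textbf{attainable} if it equals $\int\theta(\cK\ff)\,dx+O(\delta^{1/2})$ for a moderate control $\ff$ which is linear in the data. Derivatives in $\eta$ below are taken at $\eta=0$.

\begin{proposition}\label{pr:attain}
Let $f$ be slow, of size $1$, and supported in a small fixed ball about $0$. For $i=1,2$ the following functionals are attainable:
\begin{enumerate}
\item[(i)] $\int f\,\partial_\eta^nJ\,dx$, for $|n|\le9$ and $n_3\le1$;
\item[(ii)] $\int f\,\partial_{\eta_i}^n(\mathsf E\mu_3)\,dx$, for $n\le8$;
\item[(iii)] $\partial_{\eta_i}^n\int f(Y_i^\eta)\,\mathsf w_i(x,\eta)\,s(x,dy_i^\eta)\,dx$, for $n\le9$.
\end{enumerate}
Here $\mathsf w_i$ is positive near $0$ and solves $\operatorname{div}(\mathsf w_iX_i^\eta)+2p_i'\mathsf w_i=0$.
\end{proposition}

\begin{proof}
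(i) Choose numbers $\lambda_j$ such that $\sum_j\lambda_jj^k$ is $0$ for $k<n_1$ and $1$ for $k=n_1$. Take
\[
f_{jl}=d\,h^{-|n|}\lambda_j\cos(2\pi n_2l/23)\,(-1)^{n_3l}f .
\]
Linearize $\mathcal I$ in this control, fix $l'-l$, and Taylor expand in $(\eta,\eta')$. By \eqref{eq:eta} and orthogonality of characters of $\Z/46$, summation over $j,l$ kills a monomial unless its degree in $(\eta_k,\eta_k')$ is at least $n_k$ for each $k$. In particular it kills all monomials of degree less than $|n|$. For $l'=l$, the only survivor of degree $|n|$ is $\eta^n$, and its coefficient is nonzero. The Taylor remainder gains a factor $h$. By Lemma~\ref{lem:pair} we obtain a nonzero multiple of $\int f\,\partial_\eta^n(\mathsf wJ)\,dx$, with error $O(\delta d^{-C_0})$. Induction on $|n|$ removes the weight.

(ii) Up to scaling, the triad at $x$ with parameter $\eta$ equals one with parameter $(\eta_1,\tilde\eta_2,0)$. The two vectors $\mathcal X$ have the same projection to $(x,\xi^3)$, so they differ by a multiple of $\mathsf E$. Hence on $\{\eta_3=0\}$ we have
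\[
\partial_{\eta_3}J=g_1J+g_2\,\partial_{\eta_2}J+g_3\,\mathsf E\mu_3
\]
with smooth coefficients independent of $\theta$. For $u_*$ at $x=0$, the parameter $\eta_3$ does not move the triad. It changes $\phi''X_3$ by $2\eta_3\,dx_3$, which is not a multiple of $dy_2$. So $g_3\ne0$ near $0$, and (ii) follows from (i).

(iii) The controls $f_j'$ and $f_l''$ act through $(\mathsf S\psi_i,\psi_i)$. As in \eqref{eq:C0}, this equals $\int\langle sI_i\rangle\,dx$ up to a differentiable error $O((\delta d)^{-C_0}\kappa^{-1})$. The average is $\delta\,\mathsf w_i\,s(x,dy_i^\eta)$, where $\mathsf w_i$ is a superposition of the solutions $\vartheta_i^2$ of the stated equation. Take the same finite differences, in $j$ or in $l$. The effect of these controls on $a^{-6}T_{22}$ is $O(a^2\tau^C)$.
\end{proof}

\section{The relaxed system}\label{sec:rel}

\subsection{Definition and symbol}

Set $\eta_3=0$. For $i=1,2$, let $\bmu_i$ and $\mathbf s_i$ be the $9$-jets in $\eta_i$ of $\mu_i(x,dy_i^\eta)$ and $s(x,dy_i^\eta)$. Let $\mathbf s_3$ be the $8$-jet in $\eta_1$ of $s(x,\xi^3)$. The graph of $dy_i^\eta$ is invariant under the Hamiltonian flow. So \eqref{eq:mu} gives a triangular system of transport equations
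\[
\mathbf T\bmu=(\mathbf s_1,\mathbf s_2),\qquad \bmu=(\bmu_1,\bmu_2)\in\R^{20}.
\]
The $8$-jet of $J$ in $\eta_1$ has the form $\mathbf s_3+\mathbf B\bmu$, where $\mathbf B$ is a first-order differential operator. The $17$ derivatives of $\mathsf E\mu_3$ in Proposition~\ref{pr:attain}(ii) have the form $\mathbf C\bmu$, where $\mathbf C$ is a matrix function.

Let $\bn_k(x)$ be linear forms on the jets on side $k$, and let $\mathbf F(x)\in\R^{17}$. The \textbf{relaxed system} is
\begin{equation}\label{eq:relaxed}
Lw'+\sum_{k=1}^3\bn_k(S)=E,\qquad \mathbf T^t(\bn_1,\bn_2)=\mathbf B^t\bn_3+\mathbf C^t\mathbf F .
\end{equation}

We first compute $\mathbf C$ for $u_*$. Write $\mu_1=t_2^5t_3^5\hat\mu_1(t_2,t_3)$ and $\mu_2=t_1^5t_3^5\hat\mu_2(t_1,t_3)$, with $\hat\mu_i$ homogeneous of degree $-4$. By \eqref{eq:q}, $\mu_3=-t_1^5t_2^5(\hat\mu_1+\hat\mu_2)$. So $\mathbf C\bmu=0$ says that $\partial_{t_3}(\hat\mu_1+\hat\mu_2)$ vanishes to order $8$ in $t_1$ and in $t_2$. Its solutions are the jets of
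\begin{equation}\label{eq:inv}
\hat\mu_1=\alpha_3t_3^{-4}+\alpha_2t_2^{-4},\qquad \hat\mu_2=-\alpha_3t_3^{-4}+\alpha_1t_1^{-4},\qquad \alpha_k\in\R .
\end{equation}
Thus $\mathbf C$ has full rank $17$, and this persists near $x=0$ for all backgrounds. We eliminate $\mathbf F$ by pairing the second equation of \eqref{eq:relaxed} with a basis of $\ker\mathbf C$ close to \eqref{eq:inv}. We eliminate the normal part of $w'$ by applying $\pi$.

What remains is a system $\cR$ of six equations for $(v,\bn_1,\bn_2,\bn_3)$. Absorb the nonzero factor $(\pi S)_k$ into $\bn_k$. The principal symbol $\cR(\zeta)$ is then
\begin{equation}\label{eq:R}
\mathrm I=\Phi''(\zeta)v+\sum_k\bn_k\Bigl(\frac{\Phi'}{\partial_k\Phi}\Bigr),\qquad
\mathrm{II}_l=\sum_k\bn_k\Bigl(\mathsf w_k^l\,\frac{\zeta\cdot\partial_\xi p}{\partial_{\xi_k}p}\Bigr)\quad(l=1,2,3).
\end{equation}
Here $\mathsf w_k^l$ is the jet of $\mu_k\,\partial_{\xi_k}p_k/(\pi S)_k$ for the $l$-th basis vector.

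For $u_*$, put $n_{kl}=\bn_k\bigl(\xi_j^4/(\xi_j^4+\xi_l^4)\bigr)$, where $\{j,k,l\}=\{1,2,3\}$. Inserting \eqref{eq:inv} into \eqref{eq:R} gives the \textbf{model symbol}
\begin{align*}
\mathrm I_1&=\zeta_3v_2+\zeta_2v_3+n_{12}+n_{13},&\mathrm{II}_1&=\zeta_2n_{21}-\zeta_3n_{31},\\
\mathrm I_2&=\zeta_3v_1+\zeta_1v_3+n_{21}+n_{23},&\mathrm{II}_2&=\zeta_1n_{12}-\zeta_3n_{32},\\
\mathrm I_3&=\zeta_2v_1+\zeta_1v_2+n_{31}+n_{32},&\mathrm{II}_3&=\zeta_1n_{13}-\zeta_2n_{23}.
\end{align*}
Up to signs of rows, it is invariant under permutations of the indices. We regard \eqref{eq:R} as a smooth function of finitely many \textbf{parameters}: the $c_k$, the three base directions, and the jets $\mathsf w_k^l$. Near $x=0$ they are close to their model values.

\subsection{Reduction to transport equations}

The next lemma says that the three lines $\zeta_k=0$ survive the perturbation exactly.

\begin{lemma}\label{lem:symbol}
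There are finitely many indices $k(\iota)$ and vectors $Z_\iota,Z_\iota'$, smooth in $\zeta\in S^2$ and in the parameters near the model, such that
\[
\cR(\zeta)Z_\iota=\zeta_{k(\iota)}Z_\iota',
\]
and such that the $Z_\iota'$ together with the image of $\cR(\zeta)$ span $\R^6$.
\end{lemma}

\begin{proof}
The model symbol is onto when $\zeta_1\zeta_2\zeta_3\ne0$. By compactness, cutoffs and symmetry, it suffices to work near a point with $\zeta_1=0$ and $\zeta_3\ne0$. There the model cokernel is spanned by
\[
\Xi=-\zeta_2\mathrm I_2+\zeta_3\mathrm I_3+\mathrm{II}_1+\mathrm{II}_2-\mathrm{II}_3,
\]
together with $\mathrm{II}_3$ if $\zeta_2=0$.

Parametrize side $1$ by $\xi=(\xi_1,1,t)$. If $c_2=c_3=0$, then $\xi_1=0$ and both vectors below equal $(1,0,0)$. To first order in the $c_k$ we have $\xi_1=-(c_2+c_3t^3)/t$ and
\begin{align*}
\Phi'/\partial_1\Phi&=(1,\ -2c_2t^{-1}-c_3t^2,\ -c_2t^{-2}-2c_3t),\\
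\partial_\xi p/\partial_{\xi_1}p&=(1,\ 2c_2t^{-1}-c_3t^2,\ -c_2t^{-2}+2c_3t).
\end{align*}
For $\zeta_1=0$, let $\mathcal Z$ be the space of vectors $Z=(v,\bn_1,0,0)$ with $v_1=0$ and $\zeta_3v_2+\zeta_2v_3+\bn_1(1)=0$. Then $\cR$ vanishes on $\mathcal Z$ when $c_2=c_3=0$, whatever the other parameters are. Therefore $\cR|_{\mathcal Z}=c_2\cR_2+c_3\cR_3$ with smooth $\cR_2,\cR_3$.

Put $z_n=\bn_1(t^n/(1+t^4))$, so that $n_{13}=z_0$ and $n_{12}=z_4$. The nine forms $z_{-2},\dots,z_6$ are independent, since our jets have order at least $8$. At the model,
\begin{align*}
\Xi\cR_2Z&=2\zeta_2^2v_2+4\zeta_2z_3-2\zeta_3z_2,&\mathrm{II}_3\cR_2Z&=2\zeta_2z_{-1}-\zeta_3z_{-2},\\
\Xi\cR_3Z&=-2\zeta_3^2v_3+2\zeta_2z_2-4\zeta_3z_1,&\mathrm{II}_3\cR_3Z&=2\zeta_3z_1-\zeta_2z_2 .
\end{align*}
The two forms on the left are independent on $\mathcal Z$, and all four are independent if $\zeta_2=0$. So the linear map
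\[
(Z,Z^{(2)},Z^{(3)})\longmapsto(\cR_2Z+\cR Z^{(2)},\ \cR_3Z+\cR Z^{(3)})
\]
is onto at the model, where $Z\in\mathcal Z$ and $Z^{(2)},Z^{(3)}$ are arbitrary. Hence every element of its kernel extends smoothly to nearby parameters and nearby $(\zeta_2,\zeta_3)$. For such an element put $\tilde Z=Z+c_2Z^{(2)}+c_3Z^{(3)}$. Then $\cR\tilde Z=0$ for $\zeta_1=0$. Since $\cR$ is affine in $\zeta$, we get $\cR(\zeta)\tilde Z=\zeta_1Z'$ with $Z'=(\partial_{\zeta_1}\cR)\tilde Z$.

At the model choose $v=(0,-1/\zeta_3,0)$, $z_0=1$, $z_3=\zeta_2/(2\zeta_3)$, and the other $z_n$ zero. All four forms vanish, so this $Z$ extends to an element of the kernel. We find $(\Xi Z',\mathrm{II}_3Z')=(-2,1)$, which settles the case $\zeta_2\ne0$. If $\zeta_2=0$, the same construction with the indices $1$ and $2$ exchanged gives a second vector, with $(\Xi Z',\mathrm{II}_3Z')=(0,-1)$. The two vectors span the cokernel.
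\end{proof}

\begin{proposition}\label{pr:relaxed}
If $\Omega$ is small, then for slow $E$ of size $1$ the system \eqref{eq:relaxed} has on $10\Omega$ a slow solution of size $\tau^{C_0}$, linear in $E$.
\end{proposition}

\begin{proof}
Consider $\cR$ as an operator from $(v,\bn)\in H^2\oplus H^1$ to $\mathcal H=H^1\oplus L^2$, and count orders relative to these spaces. By Lemma~\ref{lem:symbol} there are pseudodifferential operators, with kernels supported near $(0,0)$, such that near $0$
\[
\cR\mathsf Z_\iota=\mathsf Z_\iota'e_{k(\iota)}+\mathsf R_\iota,\qquad
\cR\mathsf W+\sum\mathsf Z_\iota'\mathsf U_\iota=1+\mathsf R .
\]
Here $\mathsf Z_\iota$ has order $1$, $\mathsf R$ has order $-1$, and the others have order $0$. Let $\mathsf I_\iota f=\int_0^1f\circ\exp(-te_{k(\iota)})\,dt$. Near $0$,
\[
\cR\Bigl(\mathsf W+\sum\mathsf Z_\iota\mathsf I_\iota\mathsf U_\iota\Bigr)=1+\mathsf T,\qquad
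\mathsf T=\mathsf R+\sum\mathsf R_\iota\mathsf I_\iota\mathsf U_\iota .
\]

Let $\chi_\varrho(x)=\chi(x/\varrho)$. By Hardy's inequality, multiplication by $\chi_\varrho$ is bounded on $\mathcal H$ uniformly in $\varrho$. On functions with one more derivative its norm is $O(\varrho^{1/2})$. Consider $\chi_\varrho\mathsf T$ on functions supported in $B_{3\varrho}$. The part $t\le t_0$ of $\mathsf I_\iota$ contributes $O(t_0)$. For $\varrho\ll t_0$ the rest moves the support away from $B_{3\varrho}$. By pseudolocality it contributes, like $\mathsf R$, an operator which gains a derivative. So $\|\chi_\varrho\mathsf T\|\le\frac12$ for suitable $t_0$ and $\varrho$. Only finitely many derivatives of the coefficients are involved, so the choice is uniform when $K$ is large. Solving
\[
(1+\chi_\varrho\mathsf T)E'=\chi_\varrho(\pi E,0),
\]
applying the parametrix and taking real parts gives a solution on $B_\varrho$.

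It remains to estimate the derivatives of $E'$. After conjugation by an elliptic operator we may take $\mathcal H=L^2$. Fix $n$ and a large $M$, and cut off the kernels of the pseudodifferential factors to $|x-x'|\le1/M$. By \eqref{eq:bg}, this changes $\chi_\varrho\mathsf T$ by an operator $L^2\to H^n$ of norm $O(\tau^{n+1})$. Use the norm
\[
\sum_{|n'|\le n}\tau^{-|n'|}\bigl\|e^{-M(x_1+x_2+x_3)}\partial^{n'}E'\bigr\|_{L^2}.
\]
The cutoff and the weight multiply each kernel by a fixed test function of $M(x-x')$. So the truncated operators of order $0$ are bounded independently of $M$, while $\mathsf I_\iota$ and the truncation of $\mathsf R$ have norm $O(1/M)$. For $M=M(n)$ large, the truncated operator is therefore small, both in this norm and in the one with $n=0$. Hence $\|E'\|_{H^n}\lesssim\tau^{n+C_0}$, and Sobolev embedding completes the proof.
\end{proof}

\subsection{Proof of Proposition~\ref{pr:inverse}}\label{sec:end}

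Solve \eqref{eq:relaxed} on $10\Omega$, and extend $\bn_3$ and $\mathbf F$ with support in $11\Omega$. By Proposition~\ref{pr:attain}(i) and (ii), up to an error $O(\delta^{1/2}\tau^{C_0})$ we can attain
\[
\int\bigl(\bn_3(\mathbf s_3+\mathbf B\bmu)+\mathbf F\cdot\mathbf C\bmu\bigr)\,dx
=\int\bigl(\bn_3(\mathbf s_3)+\bn_1^0(\mathbf s_1)+\bn_2^0(\mathbf s_2)\bigr)\,dx,
\]
where $(\bn_1^0,\bn_2^0)$ is the causal solution of the second equation of \eqref{eq:relaxed}.

On $10\Omega$ the differences $\bn_i-\bn_i^0$ solve the homogeneous equation. The $n$-th functional in Proposition~\ref{pr:attain}(iii) is the pairing of $\mathbf s_i$ with a homogeneous solution. Its $n$-th component is $f(Y_i)\mathsf w_i$, and its higher components vanish. By descending induction on $n$, these solutions match any data on the transversal $\{x=Y_i(x)\}$ in $5\Omega$. They then agree with $\bn_i-\bn_i^0$ on $2\Omega$.

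We have found a moderate control $\ff$ such that the moderate slow tensor $E_1=E-Lw'-\cK\ff$ satisfies
\[
\int\theta(E_1)\,dx=O(\delta^{1/2}\tau^{C_0})
\]
for all test tensors supported in $2\Omega$. Mollification at scale $\tau^{-2}$ changes $E_1$ by a negligible amount. Testing against the mollifier, cut off to $2\Omega$, therefore gives $|E_1|\lesssim\delta^{1/2}\tau^{C_0}$ on $\Omega$. Since $b_0$ is large, $E_1$ has size $\tau^{-1}$ there. Extend $E_1$, repeat the construction, and sum the resulting series. \qed

\begin{thebibliography}{CCSWY18}

\bibitem[BGY83]{BGY} R.~Bryant, P.~Griffiths, D.~Yang, \emph{Characteristics and existence of isometric embeddings}, Duke Math. J. 50 (1983), 893--994.

\bibitem[Bur89]{Bur} G.~Burnett, \emph{The high-frequency limit in general relativity}, J. Math. Phys. 30 (1989), 90--96.

\bibitem[Car27]{Car} \'E.~Cartan, \emph{Sur la possibilit\'e de plonger un espace riemannien donn\'e dans un espace euclidien}, Ann. Soc. Polon. Math. 6 (1927), 1--7.

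\bibitem[CCSWY18]{CCSWY} G.-Q.~Chen, J.~Clelland, M.~Slemrod, D.~Wang, D.~Yang, \emph{Isometric embedding via strongly symmetric positive systems}, Asian J. Math. 22 (2018), 1--40.

\bibitem[Cor07]{Cor} J.-M.~Coron, \emph{Control and Nonlinearity}, Amer. Math. Soc., 2007.

\bibitem[GY88]{GY} J.~Goodman, D.~Yang, \emph{Local solvability of nonlinear partial differential equations of real principal type}, manuscript, 1988.

\bibitem[H\"or85]{Hor} L.~H\"ormander, \emph{The Analysis of Linear Partial Differential Operators III}, Springer, 1985.

\bibitem[HL18]{HL} C.~Huneau, J.~Luk, \emph{High-frequency backreaction for the Einstein equations under polarized $U(1)$-symmetry}, Duke Math. J. 167 (2018), 3315--3402.

\bibitem[HMR86]{HMR} J.~Hunter, A.~Majda, R.~Rosales, \emph{Resonantly interacting, weakly nonlinear hyperbolic waves II}, Stud. Appl. Math. 75 (1986), 187--226.

\bibitem[Jan26]{Jan} M.~Janet, \emph{Sur la possibilit\'e de plonger un espace riemannien donn\'e dans un espace euclidien}, Ann. Soc. Polon. Math. 5 (1926), 38--43.

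\bibitem[K\"al78]{Kal} A.~K\"all\'en, \emph{Isometric embedding of a smooth compact manifold with a metric of low regularity}, Ark. Mat. 16 (1978), 29--50.

\bibitem[Lon26]{Lon} Z.~Long, \emph{Smooth local isometric embeddings in dimension four}, arXiv:2611.10598.

\bibitem[NM89]{NM} G.~Nakamura, Y.~Maeda, \emph{Local smooth isometric embeddings of low-dimensional Riemannian manifolds into Euclidean spaces}, Trans. Amer. Math. Soc. 313 (1989), 1--51.

\bibitem[Nas54]{Nas} J.~Nash, \emph{$C^1$ isometric imbeddings}, Ann. of Math. 60 (1954), 383--396.

\bibitem[Ope26]{OAI} OpenAI, \emph{A smooth metric with no local isometric immersion into three-space}, preprint, github.com/openai/math, 2026.

\bibitem[Poo10]{Poo} T.~Poole, \emph{The local isometric embedding problem for 3-dimensional Riemannian manifolds with cleanly vanishing curvature}, Ph.D. thesis, Stony Brook University, 2010.

\bibitem[Sch73]{Sch} L.~Schl\"afli, \emph{Nota alla memoria del sig. Beltrami}, Ann. Mat. Pura Appl. (2) 5 (1873), 178--193.

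\bibitem[SZ07]{SZ} J.~Sj\"ostrand, M.~Zworski, \emph{Elementary linear algebra for advanced spectral problems}, Ann. Inst. Fourier 57 (2007), 2095--2141.

\bibitem[YW26]{YW} W.~Yang, Y.~Wang, \emph{Smooth local isometric and conformal embeddings in optimal dimension}, preprint, hexagon:2610.00378, 2026.

\end{thebibliography}

\end{document}
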